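\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\F}{\mathbb F}\newcommand{\A}{\mathbb A}
\newcommand{\cO}{\mathcal O}\newcommand{\cA}{\mathcal A}\newcommand{\cG}{\mathcal G}\newcommand{\cT}{\mathcal T}\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}\newcommand{\p}{\mathfrak p}\newcommand{\g}{\mathfrak g}
\newcommand{\GL}{\mathrm{GL}}\newcommand{\Frob}{\mathrm{Frob}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Spec}{Spec}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}\newtheorem{Lem}[Thm]{Lemma}\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}\newtheorem{Def}[Thm]{Definition}
\title{On residual irreducibility and adelic openness for automorphic compatible systems over CM fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
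\begin{document}
\maketitle

\begin{abstract}
Let $\pi$ be a regular algebraic cuspidal automorphic representation of $\GL_n$ over a totally real or CM field, and let $(\rho_\lambda)_\lambda$ be its compatible system of Galois representations. We impose no self-duality and no condition on $n$. Assume that the projective monodromy groups are connected and semisimple.

We prove that $\bar\rho_\lambda$ is absolutely irreducible for almost all $\lambda$, that the $\ell$-adic image is maximal in the sense of Larsen for almost all $\ell$, and that the adelic image is open in the sense of Hui and Larsen. This carries the main results of B\"ockle, Gajda and Petersen from function fields to CM fields. The main step shows that every constituent of $\bar\rho_\lambda$ occurs in the mod $\ell$ cohomology of a general linear group, in bounded weight and level.
\end{abstract}

\section{Introduction}

Let $F$ be a totally real or CM field and $\pi$ a regular algebraic cuspidal automorphic representation of $\GL_n(\A_F)$. By \cite{HLTT,Sch15} it has a semisimple compatible system $\rho_\lambda\colon G_F\to\GL_n(E_\lambda)$ over a number field $E$; for the field of definition see \cite[Thm.~1.3]{BH26}. Let $G_\lambda$ be the Zariski closure of the image and $\bar\rho_\lambda$ the semisimplified reduction.

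Regard $\rho_\ell=\bigoplus_{\lambda|\ell}\rho_\lambda$ as a representation over $\Q_\ell$. Fix a finite extension $K/F$ such that the Zariski closure $G_\ell$ of $\rho_\ell(G_K)$ is connected for all $\ell$. Choose a stable $\cO_\lambda$-lattice in each $\rho_\lambda$, and let $\cG_\ell$ be the closure of $G_\ell$ in the automorphism group of their sum. A superscript ${\rm sc}$ denotes the simply connected cover of the derived group.

The images of such a system should be as large as the groups $G_\ell$ allow. This is made precise by conjectures of Serre \cite{Se94}, Larsen \cite{La95} and Hui--Larsen \cite{HL13}. Over function fields it was proved by B\"ockle, Gajda and Petersen \cite{BGP} for geometric monodromy groups, which are semisimple, once they are connected; see also \cite{CHT17}. If the residual image is too small, they lift it to a representation with smaller monodromy. Lafforgue's theorem makes the lift automorphic, and one obtains a congruence within a finite set of cusp forms. Over a number field neither the lift nor its automorphy is available.

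We prove the number field statement under the corresponding hypothesis:
\begin{quote}
$(*)$\quad The image of $G_\lambda$ in $\mathrm{PGL}_n$ is connected and semisimple.
\end{quote}
By theorems of Serre and Hui (see \cite[\S2]{Hui23}), $(*)$ does not depend on $\lambda$. It holds, for example, if for a single $\lambda$ the group $G_\lambda$ is connected and $\rho_\lambda$ is absolutely irreducible.

\begin{Thm}\label{main}
Assume $(*)$. For almost all $\ell$ the following hold.
\begin{enumerate}
\item[(a)] For all $\lambda|\ell$, the representation $\bar\rho_\lambda$, and hence $\rho_\lambda$, is absolutely irreducible.
\item[(b)] The group scheme $\cG_\ell$ is reductive, and the derived group of its special fiber is the Nori envelope of the mod $\ell$ image.
\item[(c)] The inverse image of $\rho_\ell(G_K)$ in $G_\ell^{\rm sc}(\Q_\ell)$ is the hyperspecial subgroup $\cG_\ell^{\rm sc}(\Z_\ell)$.
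\end{enumerate}
\end{Thm}

This gives \cite[Conj.~1.3]{HL13} and \cite[Conj.~5.4]{LP95} for these systems.

\begin{Cor}\label{adelic}
Assume $(*)$. The commutators of $(\prod_\ell\rho_\ell)(G_K)$ generate an open subgroup of the restricted product $\prod'_\ell G^{\rm sc}_\ell(\Q_\ell)$. Moreover $G_\ell$ is unramified for almost all $\ell$.
\end{Cor}

For elliptic curves and modular forms such results go back to Serre \cite{Se72} and Ribet \cite{Rib}. For general systems, maximality and the passage from irreducibility to residual irreducibility are known for a set of primes of density one \cite{La95,BLGGT,PSW}. They are known for almost all primes for groups of type~A and for abelian and hyperk\"ahler varieties \cite{HL20,Hui23}.

For polarizable $\pi$, the irreducibility of $\rho_\lambda$ itself is known for a positive density of primes \cite{PT}, for density one under a condition on $n$ \cite{FW,Dai}, and for almost all $\lambda$ if $n\le6$ \cite{Hui23}. Without a polarization there are results for $n=3,4$ \cite{BH25,Sha}. We do not know how to dispense with $(*)$. It is used in Lemma~\ref{image}.

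The end of our proof follows \cite{BGP}: a reducible $\bar\rho_\lambda$ forces a congruence within a finite set. Its source is the following theorem, whose terms are defined in Section~\ref{sec-def}. Here $x'$ denotes the conjugate dual of $x$.

\begin{Thm}[Theorems \ref{summand} and \ref{boundary}]\label{main2}
If an admissible datum $\bar r=\bigoplus_i(x_i\oplus x_i')$ is automorphic, then every $x_i$ occurs in the mod $\ell$ cohomology of $\GL_{\dim x_i}$ over $F$.
\end{Thm}

We apply it to $\bar\rho_\lambda\bar\psi\oplus(\bar\rho_\lambda\bar\psi)'$, for a character $\bar\psi$ whose weights are those of no algebraic Hecke character. The proof has three steps.
\begin{enumerate}
\item Taylor--Wiles primes cannot remove the obstructions between different constituents of $\bar r$. We show that they make the corresponding equations generic.
\item If $x_i\oplus x_i'$ were not automorphic, some automorphic family would have a reducibility ideal with a simple zero. Poincar\'e duality on a compact Shimura variety forbids this.
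\item The deformation space of $x\oplus x'$ is generically singular like a cone over a Segre variety. If $x$ did not occur in the boundary of the quasi-split unitary Shimura variety, its cohomology would give too many Cohen--Macaulay modules on this cone.
\end{enumerate}

Our graded deformation rings are a version of the generalized matrix algebras of \cite{BC,WE}. Patching for reducible representations was developed by Skinner--Wiles and Pan; see \cite{Pan}. The use of self-duality of patched modules is due to Manning \cite{Man}. That only a bounded range of modules of covariants is Cohen--Macaulay is classical; see \cite{VdB}. We also use the base change argument of \cite{SW}, Ihara avoidance \cite{Tay}, the lifting method of \cite{KW}, and the passage from the boundary to the middle degree in \cite{ACC}.

Section~2 fixes notation. Section~\ref{sec-def} treats deformation rings and Section~\ref{sec-patch} patched cohomology. Sections~\ref{sec-sum} and~\ref{sec-bd} carry out the second and third steps. Section~\ref{sec-main} proves Theorem~\ref{main} and Corollary~\ref{adelic}.

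\section{Notation}
\begin{itemize}
\item From now on $F$ is a CM field containing an imaginary quadratic field, $F/F^+$ is unramified at all finite places, and $d=[F^+:\Q]$ is divisible by $4$. We write $\widetilde F$ for the Galois closure of $F$, and $\Phi$ for a CM type induced from the quadratic field.
\item $\cO$ is the ring of integers of a large finite extension of $\Q_\ell(\zeta_\ell)$, with uniformizer $\varpi$ and residue field $k$. We fix $\overline\Q_\ell\cong\mathbb C$.
\item $\eps$ is the cyclotomic character, of weight $-1$, and $c$ is a complex conjugation. We put $r'=(r^c)^\vee\otimes\eps^{1-2n}$. A \emph{polarization} is a symmetric isomorphism $r\cong r'$. It makes $\End(r)$ a $G_{F^+}$-module, as in \cite{CHT08}.
\item A place $v$ of $F$ is \emph{split} if $v\ne v^c$. Sets of split places contain at most one of $v,v^c$. The residue field $k(v)$ has $q_v$ elements.
\item A \emph{cusp form} is a regular algebraic, conjugate self-dual, cuspidal representation $\Pi$ of $\GL_N(\A_F)$ with $N$ even. We normalize its Galois representation $r(\Pi)$ by a Tate twist so that it is polarized. It satisfies local-global compatibility, and its Weil--Deligne representations are pure \cite[Thm.~2.1.1]{BLGGT}.
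\item Locally symmetric spaces are regarded as orbifolds. Their stabilizers will have order prime to $\ell$.
\end{itemize}

\section{Graded deformation rings}\label{sec-def}

We first introduce the residual representations and their deformation rings. Proposition~\ref{versal} expresses that the equations of the patched rings are generic. The last subsection deduces their local structure.

\subsection{Admissible data}

\begin{Def}
Let $\bar r=\bigoplus_{i=1}^s(x_i\oplus x_i')$ be a representation of $G_F$ over $k$ of dimension $N\le2n$. We call the $x_i,x_i'$ its \emph{constituents} and the $x_i\oplus x_i'$ its \emph{pairs}. It is an \emph{admissible datum} if the following hold.
\begin{enumerate}
\item[(A1)] $\ell>10n$ is unramified in $F$. Above $\ell$, $\bar r$ is Fontaine--Laffaille with $N$ distinct weights at each embedding, all in an interval of length less than $\ell/2-1$. Above half of the real places of $F^+$, all weights of the $x_i$ exceed all weights of the $x_j'$. Above the other half the reverse holds.
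\item[(A2)] $\bar r$ is unramified outside $\ell$ and $\Sigma\cup\Sigma^c$, for a finite set $\Sigma$ of split places. For $v\in\Sigma$ there is a character $\chi_v\neq1$ of $k(v)^\times$ such that inertia acts unipotently on all $x_i\otimes\chi_v^{-1}$ and all $x_i'$.
\item[(A3)] In the image of any subgroup of index at most $(2n)!$ in $G_{\widetilde F(\zeta_{\ell^\infty})}$, the elements with $N$ distinct eigenvalues span $\prod_y\End(y)$, where $y$ runs over the constituents.
\item[(A4)] Some $g\in G_{\widetilde F}$ has $\bar r(g)$ scalar and $\bar\eps(g)\ne1$. For each constituent $y$, some $g\in G_{\widetilde F}$ has $N$ distinct eigenvalues, has $\bar\eps(g)$ of order greater than $N$, and has eigenvalues $\alpha$ on $y$ and $\beta$ on $y'$ with $\alpha=\bar\eps(g)\beta$.
\item[(A5)] There is a prime $p$, totally split in $F$, above which $\bar r$ is unramified and no two Frobenius eigenvalues have ratio $p$.
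\end{enumerate}
\end{Def}

Fix a finite set $\cP\ni p$ of primes, totally split in $F$ and unramified for $\bar r\oplus\eps$, whose Frobenius elements generate the image of $G_{\widetilde F}$ under $\bar r\oplus\eps$. An \emph{admissible extension} $F'/F$ comes from a tower of cyclic totally real extensions of $F^+$. It is unramified above $\ell$, split above $\cP$, and its ramification indices above $\Sigma$ are powers of $\ell$. Subject to these conditions one can prescribe finitely many completions \cite[Lem.~4.1.2]{CHT08}. Sums of pairs of $\bar r$, and restrictions to admissible extensions, are again admissible data.

We call $\bar r$ \emph{automorphic} if it is the reduction of $r(\Pi)$ for a cusp form $\Pi$ with the weights of $\bar r$ that ramifies only at split places prime to $\ell$ and $\cP$.

A \emph{Taylor--Wiles prime of level $j$} is a split place $w$ with $q_w\equiv1\bmod\ell^j$ at which $\bar r(\Frob_w)$ has distinct eigenvalues. Every local lift is then a sum of characters. A \emph{link prime} is a split place whose Frobenius is as in the second half of (A4). Up to framing variables, a local lift there is given by eigenvalues $\alpha_i$ and by monodromy entries $N_{ij}$ for the $(i,j)$ with $\bar\alpha_i=q_w\bar\alpha_j$. The relations are
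\begin{equation}\label{link}
(\alpha_i-q_w\alpha_j)N_{ij}=0 .
\end{equation}
We write $\xi_w=\alpha-q_w\beta$ for the pair of eigenvalues singled out in (A4).

A \emph{smooth problem} prescribes polarized lifts that are Fontaine--Laffaille above $\ell$, satisfy the following conditions, and are unramified elsewhere.
\begin{itemize}
\item At $\Sigma$ they are minimally ramified.
\item At a finite set $Q_0$ of Taylor--Wiles primes, inertia acts by $(\theta,1,\dots,1)$ for a fixed $\theta$ of order $\ell$.
\item At a finite set $W$ of link primes, $\xi_w=0$, and $N_{ij}=0$ for the other pairs.
\end{itemize}
All these conditions are formally smooth; see \cite[\S2.4]{CHT08}, and \cite{LTXZZ} for non-split places above $\ell$.

\subsection{Generic Taylor--Wiles primes}

The automorphism group of the polarized representation $\bar r$ is a torus of rank $s$. It acts on a constituent $y$ by a character $\epsilon_y$, with $\epsilon_{y'}=-\epsilon_y$. Thus $\g=\End(\bar r)=\bigoplus_a\g_a$, where $a$ is zero or a root $\epsilon_y-\epsilon_z$ of type $C_s$. The long roots are the $2\epsilon_y$.

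Fix a smooth problem, and allow arbitrary ramification at a further set $Q$ of Taylor--Wiles primes of level $j$. Let $h^1_a$ and $h^2_a$ be the dimensions of the Selmer group and the dual Selmer group of $\g_a$, and put $e_a=h^1_a-h^2_a$. For $a\neq0$ they do not depend on $Q$. For short $a$ they do not depend on $W$ either. The Greenberg--Wiles formula and (A1) give
\begin{equation}\label{euler}
\sum_ae_a=s+N|Q|,\qquad e_a+e_{-a}=0\quad(a\text{ short}),\qquad e_{2\epsilon_y}=\tfrac12d\dim y+|W_y|,
\end{equation}
where $W_y$ is the set of link primes in $W$ chosen for $y$. For the last formula, put $m=\dim y$. The places above $\ell$ contribute $dm^2/2$, and the real places contribute $-dm(m-1)/2$.

The torus acts on the miniversal deformation ring. Let $j\to\infty$ with $|Q|$ fixed, and take limits along an ultrafilter as in \cite{Sch18}. We keep only the direct sum of the weight spaces. Obstruction theory gives a graded ring
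\[R=A/(f_1,\dots,f_t).\]
Here $A$ is the sum of the weight spaces of a power series ring over $\cO$ with $h^1_a$ variables of weight $a$, and exactly $h^2_a$ of the $f_i$ have weight $a$. We allow $f_i=0$.

The ultrapower $\Gamma$ of $G_F$ has a representation $\rho$ over $R$ whose $(y,z)$-block has entries of weight $\epsilon_y-\epsilon_z$. A generator of inertia at $w\in Q$ has eigenvalues $1+y_{w,i}$. This makes the weight zero part $R_0$ an algebra over $S=\cO[[y_{w,i}]]$. If $\mathfrak a=(y_{w,i})$, then $R/\mathfrak aR$ is the ring for $Q=\emptyset$. By \eqref{euler}, $\dim A-t=\dim S+s$.

A monomial of weight $\epsilon_y-\epsilon_z$ contains a walk from $z$ to $y$ through the constituents. Indeed, if $z\neq y$, the weight of one of its variables pairs negatively with $\epsilon_z$, and this gives the first step. Likewise a monomial of weight zero is a product of closed walks. This has three consequences.
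\begin{itemize}
\item $R_0$ is topologically generated by the traces of $\rho$.
\item The algebra $\cA=(M_N(R))_0$, with $(y,z)$-entries in $R_{\epsilon_y-\epsilon_z}$, is spanned by $\rho(\Gamma)$.
\item Let $\rho_\p$ be the semisimple representation at $\p\in\Spec R_0$. Then $y$ and $z$ belong to the same irreducible summand of $\rho_\p$ if and only if $R_{\epsilon_y-\epsilon_z}R_{\epsilon_z-\epsilon_y}\not\subset\p$.
\end{itemize}
We call $\p$ \emph{simple} if $\rho_\p$ is irreducible. A component of $\Spec R_0$ is \emph{simple} if its generic point is.

Let $\m_0$ be the maximal ideal of $R_0$. The finite algebra $\bar\cA=\cA/\m_0\cA$ does not depend on $Q$. Fix a finite set $T$ of places containing those that appear in the problem. We call $Q$ \emph{generic} if its primes split completely in $\widetilde F$ and
\begin{enumerate}
\item[(G1)] every non-zero class in $H^1(G_{F^+,T},\bar\cA^\vee(1))$ is non-zero at some $w\in Q$;
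\item[(G2)] after deleting any $dN$ primes from $Q$, the chosen Frobenius elements at the others span $\bar\cA$.
\end{enumerate}

\begin{Lem}
There are generic sets of every level and of fixed size. They can be chosen for finitely many problems over a tower of admissible extensions at once, using in each field the places above $Q$.
\end{Lem}
\begin{proof}
Let $G'$ be the image of $G_{\widetilde F(\zeta_{\ell^\infty})}$ in $\bar\cA^\times$, and $J$ the radical of $\bar\cA$. The quotient $J/J^2$ records extensions between distinct constituents. By (A3) and inflation--restriction, these stay independent on $G'$. So $G'$ spans $\bar\cA$.

Let $P=G'\cap(1+J)$. By \cite{Gur}, every extension of two constituents as $G'/P$-modules splits. Hence $J=\bar\cA\cdot(P-1)$. The span of the elements of $G'$ with distinct eigenvalues is a right $k[P]$-module, and it surjects onto $\bar\cA/J$ by (A3). It therefore equals $\bar\cA$. This allows us to arrange (G2).

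Let $L$ be the field cut out by $\bar\cA$ over $\widetilde F(\zeta_{\ell^\infty})$. The prime-to-$\ell$ part of the scalar element in (A4) is central in $\mathrm{Gal}(L/\widetilde F)$ and acts on $\bar\cA^\vee(1)$ by a scalar different from $1$. So a non-zero class $\phi$ restricts to a non-zero homomorphism on $G_L$. Choose $g\in G_{\widetilde F(\zeta_{\ell^\infty})}$ with distinct eigenvalues and $\langle\phi(G_L),g\rangle\ne0$. After multiplying $g$ by an element of $G_L$ we have $\langle\phi(g),g\rangle\ne0$. Then $\phi$ is non-zero at every prime whose Frobenius is close to $g$. The \v Cebotarev theorem gives (G1). Both conditions survive enlarging $Q$.
\end{proof}

From now on $Q$ is generic. In particular $h^2_0=0$.

\begin{Prop}\label{versal}
\begin{enumerate}
\item[(a)] For any $g_i\in R$ of the same weights as the $f_i$, there is a continuous $\cO$-derivation $\partial\colon A\to R$ of weight zero with $\partial f_i=g_i$ for all $i$.
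\item[(b)] Let $w\in T$ be a link prime at which the problem is unramified, with Frobenius eigenvalues $\alpha_i\in R_0$. There is a graded homomorphism $\phi\colon R\to R[[t_1,\dots,t_N]]$, congruent to the identity modulo $(t_i)$, with $\phi(\alpha_i)=\alpha_i+t_i$. It leaves the local representations at $W$ unchanged up to conjugacy.
\end{enumerate}
\end{Prop}
\begin{proof}
(a) By Nakayama's lemma we may replace the target by $B=R/\m_0R$. The framed ring is a power series ring over $R$ on $\g$ modulo the Lie algebra of the torus. Its weight zero derivations into $B$ are the Selmer cocycles with values in $\bar\cA$. So the weight zero derivations $R\to B$ form a space of dimension $h^1(\bar\cA)-h^0(\bar\cA)+s$.

The dual Selmer group of $\bar\cA$ vanishes by (G1), and $H^0(\bar\cA^\vee(1))=0$ by (A4). The local conditions are smooth. Hence each local term in the Greenberg--Wiles formula for $\bar\cA$ is the sum of the terms for the $\g_a$, weighted by $\dim B_a$. The dimension above is therefore $\sum_a(h^1_a-h^2_a)\dim B_a$. This is the dimension of the source of $\partial\mapsto(\partial f_i)$ minus that of its target, so the map is onto.

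(b) Work over a finite graded quotient $B$ of $R$, with $Q$ of large level, and lift one power of $(t_i)$ at a time. Prescribe the required local lifts at $W\cup\{w\}$. The obstructions lie in the dual of a group of classes in $H^1(G_{F^+,T\cup Q},\cA_B^\vee(1))$ that are trivial at $Q$. On the subquotients of this module as an $\cA$-bimodule, $H^0$ vanishes globally and $H^1(F_{w'},\cdot)$ is exact for $w'\in Q$. A non-zero class killed by $\m_0$ would thus come from $\bar\cA^\vee(1)$ and contradict (G1). Now pass to the limit.
\end{proof}

\subsection{The structure of the patched rings}

\begin{Prop}\label{local}
\begin{enumerate}
\item[(a)] $R_0$ is regular at every simple point, and its simple components have dimension $\dim S$.
\item[(b)] Let $Z$ be a simple component. Suppose it contains a non-simple point all of whose irreducible summands are unions of pairs. Then $Z$ contains such a point $\p$ with exactly two summands, for which $\cO_{Z,\p}$ is a discrete valuation ring whose maximal ideal is the reducibility ideal. No other simple component passes through $\p$.
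\end{enumerate}
\end{Prop}
\begin{proof}
Let $\p$ be any point whose summands $X_1,\dots,X_\nu$ are unions of pairs. A weight has a parity in $(\Z/2)^\nu$, obtained by summing its coordinates over each $X_i$. After localizing at $\p$, the ring $R$ has units in all weights of parity zero. So its even part is a Laurent polynomial ring over $R_{0,\p}$. The ideal generated by $\p$ and the elements of non-zero parity is prime. Let $\widehat R$ be the completion there. Its even part is faithfully flat over $R_{0,\p}$, with maximal ideal generated by $\p$.

Complete $A$ at the same point. By Proposition~\ref{versal}(a) the even equations have independent differentials, so they cut out a regular ring. For $\nu=1$ this proves (a).

In general, also eliminate the other equations that have linear terms. We obtain
\[\widehat R=B[[u_{ij}]]/(g_{ij}),\qquad g_{ij}\equiv M_{ij}u_{ij}\bmod(u)^2\qquad(i<j).\]
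Here $B$ is regular and even, $u_{ij}$ and $g_{ij}$ are vectors of parity $(i,j)$, and $M_{ij}$ has entries in $\m_B$. By \eqref{euler} the two vectors have the same length $h_{ij}$. An even derivation satisfies $\partial g_{ij}\equiv(\partial M_{ij})u_{ij}$ modulo $\m_{\widehat R}\cdot(u)$. By Proposition~\ref{versal}(a), the entries of all $M_{ij}$ are therefore independent in $\m_B/\m_B^2$. So every component of $\widehat R$ has dimension at least $\dim B\ge\sum_{i<j}h_{ij}^2$.

For (b), let $\p$ be a generic point of the non-simple locus of $Z$ that specializes to the given point. Take a component of $\widehat R$ dominating $Z$, and fix $i$. Setting all $u_{ij}$ involving $i$ equal to zero makes $\rho$ reducible. By the choice of $\p$, this cuts the component down to its closed point. Hence
\[\sum_{i'<j'}h_{i'j'}^2\le\dim B\le\sum_{j\ne i}h_{ij}\qquad\text{for every }i.\]
Not all $h_{ij}$ vanish, since $Z$ is simple. This forces $\nu=2$ and $h_{12}=\dim B=1$. Thus $\widehat R=B[[u]]/(u(m+u^2g))$, where $m$ is a uniformizer of $B$. The branch $u=0$ is not simple. The other branch is a discrete valuation ring with uniformizer $u$. Its even part has uniformizer $u^2$, which generates the reducibility ideal.
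\end{proof}

Now let $s=1$, with $\bar r=x\oplus x'$ and $m=\dim x$. By (A2), all local lifts at $\Sigma$ are block diagonal. We may then impose any conjugation-invariant closed conditions at $\Sigma$. Let $R_{\rm loc}$ be the completed tensor product of the corresponding miniversal local rings.

\begin{Prop}\label{onepair}
For $s=1$ and $Q_0=W=\emptyset$, the ring $R$ is the weightwise completion of
\[R_{\rm loc}[[z,M^+,M^-]][b^+,b^-]/(M^+b^+,\,M^-b^-).\]
Here $z$ is a set of variables, $b^\pm$ are vectors of variables of weight $\pm2\epsilon_x$, and $M^\pm$ are matrices of variables with $dm/2$ more columns than rows. The ring $R_0$ is flat over $R_{\rm loc}$, and $\mathfrak qR_0$ is prime for every prime $\mathfrak q$ of $R_{\rm loc}$. If $R_{\rm loc}$ is equidimensional of the same dimension as for the minimal conditions, then $R_0$ is equidimensional of dimension $\dim S$.
\end{Prop}
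\begin{proof}
By (G1) and Poitou--Tate duality, the weight zero part of the problem is unobstructed relative to $R_{\rm loc}$, and its tangent space surjects onto the local ones. So $R$ has a presentation over $R_{\rm loc}$ whose equations all have weight $\pm2\epsilon_x$. Such equations have the form $M^\pm b^\pm$, with $M^\pm$ of weight zero.

Apply the proof of Proposition~\ref{versal}(a) to the fiber over the closed point of $R_{\rm loc}$. That fiber is defined by the smooth condition of being locally trivial at $\Sigma$. We find that the entries of $M^\pm$ are part of a system of coordinates relative to $R_{\rm loc}$. Their sizes are given by \eqref{euler}.

Over any field, the equations $Mb=0$ with more columns than rows define an integral complete intersection. So the weight zero part of $\cO[M^\pm,b^\pm]/(M^\pm b^\pm)$ is flat with geometrically integral fibers. It is graded by total degree, so integrality is preserved by completion over a complete local domain. The dimension follows from \eqref{euler}.
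\end{proof}

We return to general $s$ and smooth problems. Put $h=\sum_{a\text{ short}}h^1_a$.

\begin{Prop}\label{cut}
Suppose that $e_a>h+1$ for all long roots $a$. Then every simple component of $\Spec R_0$ contains a point of characteristic $\ell$ whose irreducible summands correspond to the $s$ pairs.
\end{Prop}
\begin{proof}
Set the $h$ variables of short weight equal to zero. This kills all elements of short weight. As in the previous proof, the remaining equations are $M^ab^a=0$ for the long roots $a$, with matrices of independent variables. By \eqref{euler}, the resulting scheme $Y$ has dimension $\dim S+s$. The locus $b^a=0$ has codimension $e_a$ in $Y$.

A simple component is the image of a component of $\Spec R$ of dimension $\dim S+s$ through the origin. Its intersection with $Y$ and $\varpi=0$ has codimension at most $h+1$ in $Y$. So this intersection contains a point at which no $b^a$ vanishes. The image of that point in $\Spec R_0$ is as required.
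\end{proof}

\section{Patched cohomology}\label{sec-patch}

After recalling the facts we need on unitary groups, we patch their cohomology together with its duality and its Galois action.

Let $U$ be the unitary group of a Hermitian space of dimension $N$ over $F$ that is quasi-split at all finite places. Let $(p_\tau,N-p_\tau)_{\tau\in\Phi}$ be its signatures. We use three cases, which exist because $4|d$:
\begin{enumerate}
\item[(I)] all $p_\tau=0$;
\item[(II)] one $p_\tau$ equals $2$ and the others vanish;
\item[(III)] all $p_\tau=N/2$.
\end{enumerate}
Levels are hyperspecial except at split places prime to $\ell$ and $\cP$. At $v\in\Sigma$ we take the Iwahori subgroup or the parahoric subgroup of type $(N/2,N/2)$, with the Teichm\"uller lift of $\chi_v\circ\det$ on the first block. We call these the \emph{Iwahori type} and the \emph{Siegel type}. The Siegel type forces inertia to act by $\chi_v^{\oplus N/2}\oplus1^{\oplus N/2}$.

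Let $X$ be the locally symmetric space, of complex dimension $\delta$. Let $V$ be the local system over $\cO$ given by these types and the weights of $\bar r$. Let $\m$ be the ideal of the Hecke algebra attached to $\bar r$, and put $H=H^\delta(X,V)_\m$.

\begin{Thm}\label{known}
\begin{enumerate}
\item[(a)] {\rm\cite[\S5]{Lab}} A discrete cohomological representation of $U$ has a base change that is an isobaric sum of conjugate self-dual discrete representations. It is compatible with local base change at split and unramified places. Conversely, a cusp form unramified at the non-split places descends to $U$. Its finite part contributes to the discrete cohomology with Euler characteristic $\pm\prod_\tau\binom N{p_\tau}$.
\item[(b)] {\rm\cite{CS,Kos}} Under {\rm(A5)}, $H^i(X,V/\varpi)_\m=0$ for $i<\delta$, and $H^i_c(X,V/\varpi)_\m=0$ for $i>\delta$.
\item[(c)] {\rm\cite{Wed}, \cite[Appendix]{Nek}} On an eigenspace of the interior cohomology with Galois representation $r$, each $\gamma\in G_{\widetilde F}$ is annihilated by its characteristic polynomial on $\mathsf V(r)=\bigotimes_\tau\bigwedge^{p_\tau}r^\tau$.
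\end{enumerate}
\end{Thm}

Part (c) is the congruence relation at totally split primes, combined with the \v Cebotarev theorem. The relation is proved for similitude groups, and our varieties are central twists of unions of components of those. We suppress a Tate twist and the choice between $r$ and its dual, which play no role. In (a), the discrete summands of a form contributing to $H$ are cuspidal, because by (A4) no two constituents of $\bar r$ differ by $\bar\eps$.

\begin{Prop}\label{patch}
Suppose that $X$ is compact, or that its boundary cohomology vanishes at $\m$. Let $R$ be the ring for the local conditions imposed by the level.
\begin{enumerate}
\item[(a)] Patching gives a finite free $S$-module $M$ with $M/\mathfrak aM=H$, on which a quotient $\cT$ of $R_0$ acts faithfully. Every component of $\Spec\cT$ has dimension $\dim S$ and contains an eigensystem of $H[1/\ell]$.
\item[(b)] If $X$ is compact, $M$ has a perfect $S$-bilinear pairing for which $\cT$ is self-adjoint. At a place of Iwahori level, the adjoint is an anti-automorphism of the Iwahori--Hecke algebra fixing the spherical idempotent. In case {\rm(II)}, $\langle\gamma m,\gamma^cm'\rangle=\eps(\gamma)^a\langle m,m'\rangle$ for some $a\in\Z$.
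\end{enumerate}
\end{Prop}
\begin{proof}
Let $\Delta=\prod_{w\in Q}(k(w)^\times\otimes\Z_\ell)^N$, and let $X_Q$ be the usual $\Delta$-cover of Iwahori level at $Q$. Modulo $\varpi$, the Iwahori--Hecke algebra at $w$ is $k[\Z^N\rtimes S_N]$. Localize at $\m$ and at an ordering of the Frobenius eigenvalues at each $w\in Q$. The derived $\Delta$-coinvariants of the cohomology of $X_Q$ are then the localized cohomology of $X$; cf.~\cite[\S6.5]{ACC}. By Theorem~\ref{known}(b) we get a free $\cO[\Delta]$-module $M_Q$ with coinvariants $H$.

Let $T_Q$ be its Hecke algebra. Choose matrix units in the image of $T_Q[G_F]$ compatible with the polarization \cite[\S1.8]{BC}. Write the representations attached to $T_Q$ in bases adapted to them. The $T_Q$-spans of the products of matrix entries of a given total weight form a graded ring with weight zero part $T_Q$. So the deformation ring surjects onto $T_Q$ in weight zero. By local-global compatibility, $\Delta$ acts through $T_Q$ by the inertial characters. Passing to the limit proves (a).

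For (b), diagonalize the Hermitian form. Conjugating the coordinates is an automorphism of $U$ that is transpose-inverse at split places. It carries $V$ to its dual, and each of our levels and types to a conjugate of its dual. It identifies the Shimura variety with its complex conjugate \cite{BG}. Combined with Poincar\'e duality, it gives a pairing over $\cO$ with the stated properties on $H^\delta(X_Q,V)_\m$.

This module is the sum of the modules $M_Q$ for all orderings. The Hecke operator of a simple reflection at $w$, followed by a projection, maps one summand to another. It commutes with the Hecke operators away from $Q$ and with the Galois action. It is $\Delta$-semilinear and bijective on coinvariants modulo $\varpi$, hence bijective. By the Krull--Schmidt theorem $M_Q$ is self-dual over $\cO$, and so over the Gorenstein ring $\cO[\Delta]$. Primes in $Q_0$ are treated like those in $Q$, and then specialized at $\theta$. Finally pass to the limit.
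\end{proof}

In cases (II) and (III), the ultrapower $\Gamma_1$ of $G_{\widetilde F}$ acts on $M$. In case (III) we take the primes of $Q$ with distinct residue characteristics.

\begin{Prop}\label{galois}
Let $Z$ be a simple component of $\Spec\cT$ along which $\cT$ is generically reduced. Let $\kappa$ be its function field and $r$ its generic representation.
\begin{enumerate}
\item[(a)] $M\otimes\kappa$ is a direct sum of copies of $\mathsf V(r)$.
\item[(b)] Let $\p\in Z$ have height at most $dN$ and lie on no other component. For each $\tau$, the module $M_\p$ is stable under the action of $\cA_\p$ by derivations on the factor $\bigwedge^{p_\tau}r^\tau$.
\end{enumerate}
\end{Prop}
\begin{proof}
For $w\in Q$ and $\tau$ with $p_\tau\ne0$, a suitable conjugate of the inertia generator at $w$ acts on $r^\tau$ with eigenvalues $1+y_{w,i}$. It acts trivially on the other factors. It generates a dense subgroup of a maximal torus, and by (G2) the Lie algebras of these tori span $\mathfrak{gl}_N$. So $\Gamma_1$ is Zariski dense in $\prod_{p_\tau\neq0}\GL_N$.

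For (a) we argue as in \cite{Nek}. Let $G$ be the Zariski closure of $\Gamma_1$ on $(M\otimes\kappa)\oplus\mathsf V(r)$. The relation of Theorem~\ref{known}(c) holds on $G$. So the kernel $G_1$ of its action on $\mathsf V(r)$ is unipotent, and the weights of $M\otimes\kappa$ are among those of the minuscule representation $\mathsf V(r)$.

The weights of $\mathrm{Lie}\,G_1$ then lie in the root lattice. If $G_1\ne1$, some $u\ne1$ in $G_1$ therefore commutes with a maximal torus. Choose $t$ in that torus with distinct eigenvalues on $\mathsf V(r)$. Then $tu$ satisfies a separable polynomial, which is absurd. So $G_1=1$, and (a) follows.

For (b), call $w$ bad if two of the products $\prod_{i\in I}(1+y_{w,i})$ agree modulo $\p$. The differences for distinct $w$ form a regular sequence in $S$, so at most $dN$ primes are bad. For the other $w$, the derivation by any Frobenius eigenprojector is a polynomial over $\cO_{Z,\p}$ in the inertia generator. By (G2) these projectors span $\cA$.
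\end{proof}

\section{Automorphy of the pairs}\label{sec-sum}

This section proves the following theorem. We first prove it over an admissible extension, by raising the level and then lowering it again. We then descend to $F$.

\begin{Thm}\label{summand}
If $\bar r$ is automorphic, then each pair $x\oplus x'$ is automorphic. The cusp form can be taken minimally ramified at $\Sigma$ and unramified elsewhere.
\end{Thm}

Replace $\bar r$ by a smallest sum of pairs that contains $x$ and is automorphic over some admissible extension. By Theorem~\ref{known}(a), every eigensystem in any of the modules $H$, over any admissible extension, then comes from a cusp form. By (A3), base changes of these forms remain cuspidal, since a self-twist would make the trace vanish on a coset.

\subsection{Changing the level}

\emph{Minimal level} means the Siegel type at $\Sigma$, the type $\theta$ at $Q_0$, and hyperspecial level elsewhere.

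\begin{Lem}\label{lower}
Consider case {\rm(I)} over an admissible $F_1$, with a level that is parahoric outside $\Sigma\cup Q_0$. There is an admissible $F_3/F_1$, split at $Q_0$, with the following property. If $Q$ splits in $F_3$, every point of $\Spec\cT/\varpi$ restricts to a point of the patched Hecke algebra of minimal level over $F_3$.
\end{Lem}
\begin{proof}
This is the argument of \cite{SW}. Choose $F_2/F_1$ such that $q_v\equiv1\bmod\ell$ at the places where the level is not minimal. Base change gives a map from the Hecke algebra of Iwahori level over $F_2$ to the given one. Twist the Iwahori type by $N$ distinct characters of order dividing $\ell$. This does not change the module modulo $\varpi$. Forms of the twisted type are principal series at these places. They acquire minimal level over an extension $F_3$ with ramification index $\ell$ there, which gives a second map of Hecke algebras.

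These maps persist on the patched spectra. Indeed, if $tM_Q\subset\m_S^iM_Q$, then $t^b\in\m_S^iT_Q$ by the Cayley--Hamilton theorem, where $b$ is the rank of $M_Q$.
\end{proof}

Any automorphic lift acquires Iwahori level after an admissible base change. So there is an admissible $F_1$ over which $\bar r$ has a lift of minimal level. Suppose from now on that $s\ge2$. By the freeness of $M_Q$, we may take $Q_0$ to be a single Taylor--Wiles prime.

\begin{Lem}\label{irred}
If a cusp form $\Pi$ lifts $\bar r$ and has type $\theta$ at a prime, then $r(\Pi)$ is irreducible.
\end{Lem}
\begin{proof}
By \cite[Thm.~1.7]{PT}, some member $r_1$ of the compatible system of $\Pi$ is irreducible. If $r_1$ were induced, the traces of the system would vanish on a coset of a normal subgroup of index at most $N!$. This contradicts (A3). The Hodge--Tate weights are distinct, so the identity component of the monodromy group of $r_1$ acts irreducibly.

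Its Lie algebra is normalized by a pseudo-reflection of order $\ell$, and hence contains $\mathfrak{sl}_N$ \cite[Thm.~1.4]{Katz}. The semisimple rank is constant in the system \cite{Hui13}. So the monodromy group of $r(\Pi)$ contains $\mathrm{SL}_N$ as well.
\end{proof}

Thus all components of the algebras $\cT$ below are simple. Let $\Pi$ be a classical point satisfying a smooth problem. By purity, exactly one of the two factors in \eqref{link} vanishes at $\Pi$ for each $(i,j)$. Near $\Pi$ the smooth problem therefore agrees with the one that is unrestricted at the link primes. By Proposition~\ref{local}(a), $R_0$ is regular at $\Pi$. So $\Pi$ lies on a unique component, $\cT=R_0$ near $\Pi$, and $M$ is free there. Its rank is the multiplicity of $\Pi$ in $H$, which is given by Theorem~\ref{known}(a).

\begin{Lem}\label{raise}
For every finite set $W$ of link primes of $F_1$ outside $\cP$, some cusp form satisfies the smooth problem defined by $W$.
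\end{Lem}
\begin{proof}
Let $\Pi$ be a form for $W$, and let $w$ be a further link prime. Patch in case (I), with Iwahori level at $w$ and the parahoric of type $(1,N-1)$ at $W$. Let $Z$ be the component through $\Pi$. On $Z$, the module $M$ has rank $N!$. It is the sum of the weight spaces of rank one for the Bernstein subalgebra at $w$.

Use Proposition~\ref{versal}(b) to move the generic point of $Z$ until the eigenvalues at $w$ are generic subject to $\xi_w=0$. The resulting point lies on $Z$. It is simple, because $\phi(R_a)$ generates $R_a$ by Nakayama's lemma. Its local representations at $W$ are unchanged. Let $\p\in Z$ be a height one point with $\xi_w\in\p$ that specializes to it. Then $\p$ is simple, and $\cO_{Z,\p}$ is a discrete valuation ring. Some derivation has $\partial\xi_w=1$, so $\xi_w$ is a uniformizer.

Suppose that $Z$ is the only component of $\Spec\cT$ through $\p$. Then $\cT_\p=\cO_{Z,\p}$, and $M_\p/\p M_\p$ is a self-dual Iwahori--Hecke module. The intertwiner exchanging $\alpha_i$ and $\alpha_j$ has square $(\alpha_i-q_w\alpha_j)(\alpha_j-q_w\alpha_i)$, up to a unit. For the chosen pair this is a uniformizer, and for all others it is a unit.

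So $M_\p/\p M_\p$ has the two constituents of a reducible principal series. It is non-split, because of two maps whose product is a uniformizer one is invertible. Exactly one constituent is spherical. But duality exchanges the submodule and the quotient and preserves sphericity, a contradiction.

Hence another component $Z'$ passes through $\p$. By \eqref{link}, it satisfies the same conditions at $W$ as $Z$. It is ramified at $w$, since the ring for $W$ is regular at $\p$. By \eqref{link} again, it satisfies the condition for $W\cup\{w\}$. Take a classical point of $Z'$.
\end{proof}

\subsection{The parity obstruction}

\begin{Prop}
The case $s\ge2$ does not occur.
\end{Prop}
\begin{proof}
By \eqref{euler} we can choose $W$ so that Proposition~\ref{cut} applies, because $h$ does not depend on $W$. By Lemma~\ref{raise}, the patched Hecke algebra then has a point of characteristic $\ell$ whose summands correspond to the pairs. These summands remain irreducible over $F_3$, by (A3) and Clifford theory. By Lemma~\ref{lower}, the restricted point lies on a component $Z$ of the patched Hecke algebra of minimal level over $F_3$.

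Work over $F_3$ and pass to case (II). A classical point of $Z$ also contributes there. So $Z$ is again a component of $\Spec\cT$, and $M$ has rank $\binom N2$ on it. Let $\p\in Z$ be given by Proposition~\ref{local}(b). All components of $\Spec\cT$ are simple, so $\cT_\p=\cO_{Z,\p}$.

By Propositions~\ref{patch} and~\ref{galois}, $M_\p$ is a self-dual lattice in $\bigwedge^2r$ that is stable under $\cA_\p$. The monodromy group of $r$ is $\GL_N$. So the pairing is a multiple of the one induced by the polarization of $r$.

Write $r=(L_1\oplus L_2)\otimes\kappa$, with $L_1\perp L_2$ and $\End(L_1)\times\End(L_2)\subset\cA_\p$. Let $a_{12}$ and $a_{21}$ be the valuations of the off-diagonal ideals of $\cA_\p$. Then $a_{12}+a_{21}=1$. The polarization on $L_i$ is a perfect pairing times an element of some valuation $v_i$. Its adjoint exchanges the off-diagonal blocks, so $v_1-v_2=\pm(a_{12}-a_{21})$ is odd.

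Since $M_\p$ is stable under $\End(L_1)\times\End(L_2)$, it is an orthogonal sum of multiples of $\bigwedge^2L_1$, $L_1\otimes L_2$ and $\bigwedge^2L_2$. Rescaling a summand changes the valuation of the pairing by an even number. Self-duality therefore requires $2v_1\equiv v_1+v_2\bmod2$, a contradiction.
\end{proof}

\subsection{Descent}

\begin{proof}[Proof of Theorem~\ref{summand}]
We now know that $\bar r=x\oplus x'$ has a lift of minimal level over an admissible $F'$, with $Q_0=\emptyset$. Enlarge $F'$ so that at each $v$ above $\Sigma$ we have $q_v\equiv1\bmod\ell$ and both $x$ and $x'$ are scalar.

Consider two conditions at these places, on each block after untwisting by $\chi_v$. In the first, inertia is unipotent. In the second, its eigenvalues are distinct prescribed characters of order dividing $\ell$. By \cite[\S3]{Tay}, the two rings $R_{\rm loc}$ have the expected dimension and the same special fiber. The second is irreducible. For the first, each generic point of the special fiber lies on a unique component. By Proposition~\ref{onepair}, the two rings $R_0$ have the same properties.

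The two patched modules in case (I) agree modulo $\varpi$ and are supported on unions of components. So both have full support. Hence the unpatched unipotent ring over $F'$ is finite over $\cO$, and its points in characteristic zero are automorphic.

Now consider the minimal problem over $F$. By Proposition~\ref{onepair}, $R_0/\mathfrak aR_0$ has dimension at least one. It is finite over the ring for $F'$, because it is generated by traces, and a representation that restricts to $\bar r$ on $G_{F'}$ has finite image. So it has a point $r$ in characteristic zero.

The restriction of $r$ to $G_{F'}$ is automorphic. It is also irreducible, since by (A1) no algebraic Hecke character has the weights of $\det x$. Solvable descent \cite[Lem.~2.2.2]{BLGGT} completes the proof.
\end{proof}

\section{Occurrence in the boundary}\label{sec-bd}

We now pass from a pair to its constituent. Let $\bar r=x\oplus x'$ with $m=\dim x$, and consider case (III). At $v\in\Sigma$ take the Siegel type if inertia acts semisimply on $\bar r$, and the Iwahori type otherwise.

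\begin{Thm}\label{boundary}
If $\bar r$ is automorphic, then $H^*(\partial X,V/\varpi)_\m\ne0$ for the Borel--Serre boundary $\partial X$. Consequently $x$ occurs in the mod $\ell$ cohomology of $\GL_m$ over $F$.
\end{Thm}
\begin{proof}
Suppose the boundary cohomology vanishes. By Theorems~\ref{summand} and~\ref{known}, $H\ne0$. Patch, with $R_{\rm loc}$ reduced and flat over $\cO$. By Proposition~\ref{onepair}, the support of $M$ contains a component $Z$ of the reduced scheme $\Spec R_0$, and $Z$ is simple.

Let $\p$ be the generic point of the locus $b^+=b^-=0$ in $Z$. It lies on no other component. Put $D=\cO_{Z,\p}$ and $e=dm/2\ge2$. The matrices $M^\pm$ have full rank at $\p$. So $\dim D=2e-1$, and
\[\cA_\p=\begin{pmatrix}M_m(D)&M_m(B)\\M_m(C)&M_m(D)\end{pmatrix},\]
where $B$ and $C$ are fractional ideals with $e$ generators each and $BC=\m_D$.

Apply Proposition~\ref{galois}. Under the diagonal matrix units, $M_\p$ is the direct sum of its weight spaces. Each is a non-zero maximal Cohen--Macaulay $D$-module, which we regard as a lattice in the multiplicity space.

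Start from the weight of $\bigotimes_\tau\bigwedge^mr^\tau$ that uses only basis vectors belonging to $x'$. Replace these vectors one at a time by those belonging to $x$. This takes $dm=2e$ steps and gives lattices $M_0,\dots,M_{2e}$ with
\[BM_i\subset M_{i+1},\qquad CM_{i+1}\subset M_i .\]
Both inclusions are equalities away from $\m_D$. The generators of $B$ give a Koszul complex
\[0\to M_0\to M_1^{e}\to\dots\to M_{e-1}^{e}\to M_e\to0,\]
which is exact away from $\m_D$. Its $e+1$ terms have depth $2e-1\ge e+1$. By the acyclicity lemma it is exact, so $M_e=BM_{e-1}$.

The same argument for $C$, applied to $M_{2e-1},\dots,M_{e-1}$, gives $M_{e-1}=CM_e$. Thus $M_e=\m_DM_e$, which contradicts Nakayama's lemma.

For the last assertion, recall that every boundary eigensystem comes from a Levi subgroup and has a correspondingly decomposed Galois representation; see \cite{Sch15,NT} and the proof of \cite[Thm.~2.4.2]{ACC}. Since $x$ is irreducible, only the Siegel parabolic contributes. Its Levi subgroup is $\GL_m$ over $F$, and the representation there is a Tate twist of $x$ or $x'$. Conjugate duality exchanges these two cases.
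\end{proof}

\section{Residual irreducibility and adelic openness}\label{sec-main}

We attach an automorphic admissible datum to $\bar\rho_\lambda$, and then deduce the results of the introduction.

By $(*)$, no base change of $\pi$ has a self-twist. After a solvable base change we may therefore assume that $F$ is as in Section~2. We may also assume that $\pi$ has Iwahori-fixed vectors everywhere, and ramifies only at a set $\Sigma_\pi$ of split places with $q_v>2$ and at their conjugates. By \cite{Var}, inertia away from $\ell$ acts unipotently on $\rho_\lambda$.

Let $J_\tau$ be the expected Hodge--Tate weights of $\pi$. Fix an integer $k_0$ that is large relative to $\pi$. Put $k_\tau=k_{\tau c}=k_0$ above half of the real places, and $k_\tau=k_{\tau c}=-k_0$ above the others. Fix a prime $p$, totally split in $F$, above which $\pi$ is unramified. Throughout, $\ell$ is large in terms of these choices, and $\bar\rho=\bar\rho_\lambda$.

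We recall from \cite{JS} that the unitarily normalized Satake parameters of $\pi$ satisfy
\begin{equation}\label{JS}
q_v^{-1/2}<|\alpha|<q_v^{1/2}.
\end{equation}

\subsection{An automorphic datum}

\begin{Lem}\label{char}
Fix integers $n_\tau$, a place $v$ and an algebraic number $\beta$. Let $\ell$ be large, and let $\chi$ be a mod $\ell$ character of $G_F$ that is unramified outside $\ell$ and has inertial weights $n_\tau$. Then $w=n_\tau+n_{\tau c}$ is independent of $\tau$. If $\chi$ takes the value $\beta$ on the geometric Frobenius at $v$, then $|\beta|=q_v^{w/2}$.
\end{Lem}
\begin{proof}
Class field theory gives $\prod\tau(u)^{n_\tau}\equiv1$ for units $u$. It also gives $\prod\tau(a)^{n_\tau}\equiv\beta^b$ if $(a)=v^b$. For large $\ell$ these congruences are equalities. Now apply the unit theorem and the product formula.
\end{proof}

Let $k_1$ be a finite field containing the residue fields above $\ell$ and all eigenvalues of $\bar\rho$. We choose a character $\bar\psi\colon G_F\to\overline\F_\ell^\times$ with the following properties.
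\begin{itemize}
\item Its inertial weights above $\ell$ are the $k_\tau$.
\item It is tamely ramified at $\Sigma_\pi$, by fixed non-trivial characters.
\item It is otherwise ramified only at a set $\Sigma_\psi$ of split places of residue characteristic greater than $\ell$. There it is tame, of order greater than $n$ on inertia. For one $w_1\in\Sigma_\psi$, the image of inertia is $k_1^\times$.
\item Its values above $p$ are such that $\bar r=\bar\rho\bar\psi\oplus(\bar\rho\bar\psi)'$ satisfies (A5).
\end{itemize}
The last condition can be met by \eqref{JS}. To construct $\bar\psi$, prescribe it at the places named. Chevalley's theorem \cite{Che} extends it at the cost of tame ramification at further primes of degree one. These can be taken with $q_w\equiv1$ modulo a large prime $p_1$. Multiplying by a character of $p_1$-power order, constructed in the same way, makes the orders of inertia large. We put $\Sigma=\Sigma_\pi\cup\Sigma_\psi$.

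\begin{Prop}\label{seed}
The representation $\bar r$ is the reduction of a sum $\bigoplus r(\Pi_j)$ for cusp forms $\Pi_j$ unramified outside $\Sigma\cup\Sigma^c$. It satisfies {\rm(A1)}, where the $x_i$ are the constituents of $\bar\rho\bar\psi$.
\end{Prop}
\begin{proof}
Take case (III) with $N=2n$, so that $\delta=dn^2$. Use the Iwahori type at $\Sigma_\pi$, the Siegel type at $\Sigma_\psi$, and the weights
\[(J_\tau+k_\tau)\cup(2n-1-J_{\tau c}-k_\tau).\]

For large $\ell$, the cohomology of $\GL_n$ at the level of $\pi$, localized at $\bar\rho$, is torsion free and involves only $\pi$. It agrees with the compactly supported cohomology. Its Betti numbers are $b\binom{dn-1}{i-q_0}$, with $b>0$ and $q_0=dn(n-1)/2$ \cite[Lem.~3.14]{Clo}.

Twist the coefficients by the powers of the determinant given by the $k_\tau$, and by the $\chi_v$. Modulo $\varpi$ this only twists the cohomology by $\bar\psi\circ\det$. Over $\cO$ the cohomology becomes torsion, because the central character has infinite order on the units. By the universal coefficient theorem, the twisted $H^i$ has $b\binom{dn-2}{i-q_0-1}$ cyclic factors. In particular it is non-zero for $i=\delta/2$.

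The Siegel stratum of $\partial X$ contains a torus bundle over the space for $\GL_n$; see \cite{NT}. The twisted local system is the piece of the cohomology of the fibers that has top degree at half of the real places and degree zero at the others. It thus lies in degree $\delta/2$. It is a direct summand, since it is singled out by its extremal character under $(\cO_F/\ell)^\times$.

The map from the compactly supported to the ordinary cohomology of the stratum factors through $H^*(\partial X)$. Hence $H^\delta(\partial X,V)_\m\ne0$. By Theorem~\ref{known}(b), $H$ is torsion free and surjects onto this group. By \cite{Fra} and Theorem~\ref{known}(a), $\bar r$ is therefore the reduction of a conjugate self-dual isobaric sum of cuspidal representations $\sigma$ with the above weights.

Let $\sigma$ have rank $a+a'$, where $a$ dimensions of its reduction come from $\bar\rho\bar\psi$ and $a'$ from the dual. By Clozel's purity lemma \cite[Lem.~4.9]{Clo}, its weights satisfy $I_{\tau c}=w-I_\tau$ for an integer $w$. Apply Lemma~\ref{char} to the determinant of its reduction, with the powers of $\bar\psi$ and $\bar\psi^c$ removed. Since $k_\tau$ is not constant, we get $a=a'$. Then \eqref{JS} gives $|w-(2n-1)|<1$, so $w=2n-1$. Thus $\sigma$ and its conjugate dual have the same weights, and by regularity they coincide.

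It follows that $\bar r$ is Fontaine--Laffaille with the above weights. Let $x$ be a constituent of $\bar\rho\bar\psi$, with $b_\tau$ weights outside $J_\tau+k_\tau$. The weights of $\det(x\bar\psi^{-1})$ at $\tau$ and $\tau c$ have sum $-2k_\tau(b_\tau+b_{\tau c})+O(1)$, where the error depends only on $\pi$. By Lemma~\ref{char} this sum is constant. As $k_\tau$ takes both signs and $k_0$ is large, all $b_\tau$ vanish. This proves (A1). It also shows that each $\sigma$ reduces to a sum of pairs, and so has even rank.
\end{proof}

\begin{Lem}\label{image}
The datum $\bar r$ is admissible. The constituents of $\bar\rho$ stay irreducible under the subgroup of the image generated by elements of order $\ell$.
\end{Lem}
\begin{proof}
Only (A3) and (A4) remain. By Proposition~\ref{seed}, the tame inertia weights of $\bar\rho$ are bounded. So \cite[\S3]{Hui23} applies to the Weil restriction of $\rho_\bullet\oplus\rho_\bullet^c$. It gives a fixed finite Galois extension $L/F$ and connected reductive groups over $\F_\ell$ that contain the residual image of $G_L$ with bounded index. Their derived groups are the Nori groups $\mathbf H$. On each subrepresentation they have the same formal bi-character as the $\ell$-adic monodromy group.

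By $(*)$, their connected centers act by scalars on $\bar\rho$ and on $\bar\rho^c$. Let $H^+$ be the subgroup of the image generated by elements of order $\ell$. It is perfect and has bounded index in $\mathbf H(\F_\ell)$. For a constant $C$, every $C$-th power in $G_F$ acts as an element of $H^+$ times scalars on $\bar\rho$ and $\bar\rho^c$.

The tame inertia weights are bounded and distinct. So the $C$-th power of a generator of tame inertia has distinct eigenvalues, and the weights of $\mathbf H$ on $\bar\rho$ are distinct. The same is then true for $G_\lambda$. By connectedness, each coset of $G_L$ contains a fixed Frobenius element whose $C$-th power has distinct eigenvalues. For large $\ell$ this persists modulo $\lambda$, so this element preserves each $H^+$-constituent. This proves the second assertion.

The groups $\mathbf H$ form a bounded family. By the Lang--Weil bounds, the elements of $H^+$ with distinct eigenvalues on both $\bar\rho$ and $\bar\rho^c$ span the same space as $H^+$. Consider a subgroup as in (A3). Its image contains $H^+$, since $H^+$ is perfect and generated by elements of order $\ell$. Inertia at $w_1$ supplies the block scalars $(t,1)$, for $t$ in a subgroup of bounded index in $k_1^\times$. These separate the two halves of $\bar r$, and (A3) follows.

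Finally, take the $C$-th power of an inertia element above $\ell$ on which $\bar\eps$ has order $\ell-1$. Correct it by an element of the commutator subgroup and by inertia at $w_1$. We get $g$ with $\bar r(g)$ scalar and $\bar\eps(g)$ of large order. Multiply a power of $g$ by a regular element of $H^+$ and by a suitable $(t,1)$. This achieves $\alpha=\bar\eps(g)\beta$ for any chosen $y$. The eigenvalues are distinct unless $\bar\eps(g)$ takes one of at most $n^2$ values. This proves (A4).
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{main}(a)]
Let $x$ be a constituent of $\bar\rho\bar\psi$ of dimension $m$. By Proposition~\ref{seed}, Lemma~\ref{image} and Theorems~\ref{summand} and~\ref{boundary}, it occurs in the cohomology of $\GL_m$. We bound the weight and the level.

The coefficient system is a constituent of $V/\varpi$ tensored with the exterior algebra of the dual of the unipotent radical. So its weight is bounded independently of $\ell$. The level at $\Sigma_\pi\cup\Sigma_\pi^c$ is bounded too.

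At $w\in\Sigma_\psi$, the Siegel type induces parahoric types on $\GL_m(F_w)\times\GL_m(F_{w^c})$. The character $\chi_w\circ\det$ lives on a block of some size $a$ at $w$, and on a block of size $m-a$ at $w^c$. Comparing the central character with $\det x$ gives $\chi_w^a=\chi_w^m$. Since $\chi_w$ has order greater than $n$, we get $a=m$. After twisting by $\bar\psi^{-1}$, the level at $w$ and $w^c$ is hyperspecial.

Thus every constituent of $\bar\rho$ occurs in one of finitely many cohomology groups. For large $\ell$ these are torsion free. By \cite{Fra}, every constituent is then the reduction of one of finitely many isobaric representations.

Suppose $\bar\rho_\lambda$ were not absolutely irreducible for infinitely many $\lambda$. One and the same isobaric sum with at least two terms would be congruent to $\pi$ infinitely often. It would have the same Satake parameters as $\pi$ at almost all places. This contradicts the cuspidality of $\pi$ by \cite{JS}.
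\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}(b), (c) and of Corollary~\ref{adelic}]
We follow \cite[\S\S5--7]{BGP}. By (a) and Lemma~\ref{image}, the reduction of the lattice is a sum of modules that are absolutely irreducible over the fields $k_\lambda$ under the Nori envelope $\mathbf H$.

For large $\ell$ the scheme $\cG_\ell$ is smooth. Its special fiber acts semisimply, so it is reductive; see \cite[Prop.~1.3]{LP95} and \cite[Thm.~1]{Win}. Its weights are bounded, so the special fiber is saturated and contains $\mathbf H$. By \cite[\S3]{Hui23}, the two groups have the same semisimple rank.

If $\mathbf H$ were a proper subgroup of the derived group, it would centralize a non-central element by the theorem of Borel and de Siebenthal. That element would act by a scalar on each irreducible summand, which is absurd. This proves (b).

The inverse image of $\rho_\ell(G_K)$ in $\cG^{\rm sc}_\ell(\Z_\ell)$ contains the lifts of all commutators. By (b) it surjects onto $\cG^{\rm sc}_\ell(\F_\ell)$. It is the whole group by \cite[Prop.~2.6]{La95}, which proves (c).

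By (b), $G_\ell$ is unramified for almost all $\ell$. The family $(\rho_\ell)$ is almost independent by Serre's criterion \cite{Se13}. Adelic openness now follows from (c) and \cite[Thm.~3.8]{HL13}.
\end{proof}

\end{document}
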